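# Sharp Gaussian Approximation for High Dimensional Time Series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately the maximum of a sum of $n$ weakly dependent $p$-dimensional vectors is approximated by its Gaussian analogue, with no condition on the covariance matrix beyond a lower bound on its diagonal. Under sub-exponential tails and geometric decay of the physical dependence measure, the worst-case Kolmogorov distance for $p\ge n$ is of exact order
$$1\wedge n^{-1/2}\{(\log p)^{5/2}+(\log p)^{3/2}(\log n)^2\}.$$
The approximation is therefore uniformly valid if and only if $\log p=o(n^{1/5})$. We also find the exact order for lighter tails, and obtain $n^{-1/2}$ rates, up to logarithms, under polynomial decay. The main tool is the optimal bound $n^{-1/2}\log^{3/2}(pn)$ for bounded independent vectors with arbitrary covariance. It proves a conjecture of Chernozhukov, Chetverikov, Kato and Koike whenever $p$ is at least a power of $n$.

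## 1. Introduction

Simultaneous inference for many parameters of a time series rests on a Gaussian approximation to the largest coordinate of a normalized sum. Chernozhukov, Chetverikov and Kato [5] obtained such an approximation for independent data, with $p$ exponentially large. Zhang and Cheng [19] carried it over to time series under the dependence measure of Wu [17]. The leading term of their main result, Theorem 3.3, is $n^{-1/8}M^{1/2}$ times logarithms, where $M$ is the range of an $M$-dependent approximation. With sub-exponential tails and geometric decay, it allows $p=\exp(n^b)$ for $b<1/11$.

Later work [4, 18, 20] refined the conditions and the rates, but the rates remain polynomially slower than $n^{-1/2}$, which is the correct order in dimension one [11]. Rates near $n^{-1/2}$ for dependent vectors are known under restrictions on the covariance. Bong, Kuchibhotla and Rinaldo [3] treat $M$-dependent data with eigenvalues bounded below. Su and Sun [16] treat martingales with sparse correlations and concentrated quadratic variation.

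For independent data with unrestricted covariance, the rate $n^{-1/4}$ of [6] was improved to $n^{-1/3}$ in [10], and then to $n^{-1/2}$ up to logarithms in [7, 13]. The best bound for bounded vectors, due to Chernozhukov, Chetverikov, Kato and Koike [7], is $n^{-1/2}(\log p)^{3/2}(\log n)^{1/2}$. Only the last factor could be superfluous [7, 8]. It can be dropped for nondegenerate covariance [1] or under a gap in the pairwise correlations [7], and its removal in general is conjectured in [7].

In this paper we remove that factor when $p\ge n^c$, and use the result to find the exact order of the error for geometrically dependent series. A separate argument handles polynomial decay.

We use the Slepian–Stein interpolation of [5] and logistic smoothing as in [7]. The log-concavity of the partial derivatives of a smoothed orthant indicator was exploited by Lopes and Masini [13], and our quadratic form $Q$ is a version of their facet sensitivity. Our boundary estimate follows Nazarov [14]; related estimates appear in [7, 9, 10]. Conditioning on separating blocks follows Jirak [11], and the recursive use of anti-concentration follows Bolthausen [2].

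The main new device is a change of variables in the test function. The interpolation error is governed by a Fisher information that can be of order $1/t$ at time $t$, and integrating it produces a logarithm. We shift each coordinate by a small multiple of the logarithm of the corresponding partial derivative. This is an entropic analogue of sup- and inf-convolution [12], and it creates a drift of definite sign that absorbs the Fisher information.

Section 2 states the results. The proofs are in the supplementary material.

## 2. Gaussian Approximation Theory

Let $x_i=\mathcal G(\dots,\epsilon_{i-1},\epsilon_i)\in\mathbb R^p$ be centered and square integrable, with i.i.d. $\epsilon_i$ and $n,p\ge3$. Put $X=n^{-1/2}\sum_{i=1}^nx_i$ and $Y\sim N(0,\operatorname{Cov}X)$. Let $T_X,T_Y$ be their largest coordinates, and set
$$\rho_n=\sup_t|P(T_X\le t)-P(T_Y\le t)|,\qquad \sigma^2=\min_j\operatorname{Var}X_j>0,\qquad L=\log(pn).$$
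For random vectors $U,V$, with inequalities read coordinatewise, define
$$d(U,V)=\sup_b|P(U\le b)-P(V\le b)|,\qquad \kappa_U(w)=\sup_b\{P(U\le b+w\mathbf 1)-P(U\le b)\}.$$
For centered $U$, let $Z_U\sim N(0,\operatorname{Cov}U)$ and $\rho(U)=d(U,Z_U)$. Thus $\rho_n\le\rho(X)$. Passing to $(x_i,-x_i)$ extends our upper bounds to all rectangles. Implied constants are absolute unless stated otherwise.

For a Gaussian vector $Z$ with unit variances, Nazarov's argument (recalled in Lemma S.3) gives
$$\kappa_Z(w)\le w(1+E\|Z\|_\infty)\lesssim w\sqrt{\log(ep)}.\tag{2.1}$$

### 2.1. General framework: independent vectors

**Theorem 2.1.** *Let $W=\sum_i\xi_i$ be a finite sum of independent centered vectors with $\|\xi_i\|_\infty\le\delta\le1$ and $\operatorname{Var}W_j=1$ for all $j$. Let $Z=Z_W$. Then*
$$\rho(W)\lesssim\kappa_Z\big(\delta\log(ep/\delta)\big)\lesssim\delta\,\log(ep/\delta)\,E\|Z\|_\infty .$$

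The conjecture in [7] is that $\rho(W)\lesssim\delta\log(ep)E\|Z\|_\infty$, which matches the lower bounds there. Theorem 2.1 proves it for $p\ge\delta^{-c}$, with a constant depending on $c>0$. We do not settle it for $p=\delta^{-o(1)}$.

### 2.2. Dependence structure I: $M$-dependent time series

**Theorem 2.2.** *If $x_i$ is a function of $\epsilon_{i-M},\dots,\epsilon_i$ and $\|x_i\|_\infty\le B$, then*
$$\rho(X)\lesssim \frac{B(M+1)L^{3/2}}{\sigma\sqrt n}.$$

### 2.3. Dependence structure II: weakly dependent time series

Let $\theta_{k,j,q}$ be the $L^q$ norm of the change in $x_{kj}$ when $\epsilon_0$ is replaced by an independent copy. Put $\Theta_{M,j,q}=\sum_{k\ge M}\theta_{k,j,q}$ and $x_i^{(k)}=E[x_i\mid\epsilon_{i-k},\dots,\epsilon_i]$.

**Assumption 2.1.** For some $\alpha\in[1,\infty]$, $q\in[2,\infty)$, $\varrho\in(0,1)$ and $\mathfrak D>0$, and for all $j,k$,
$$E\exp\{(|x_{0j}|/\mathfrak D)^\alpha\}\le2,\qquad\theta_{k,j,q}\le\mathfrak D\varrho^k.$$
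For $\alpha=\infty$ the first condition means $|x_{0j}|\le\mathfrak D$.

Our main result is the following.

**Theorem 2.3.** *(i) For any $B>0$, $M\ge0$ and $q\ge2$, with $\gamma_B=nB^{-2}E(\|x_0\|_\infty-B)_+^2$,*
$$\rho(X)\lesssim_q\frac{B(M+1)L^{3/2}}{\sigma\sqrt n}+\gamma_B+\Big(\frac{\sqrt L}{\sigma}\Big)^{q/(1+q)}\Big(\sum_{j=1}^p\Theta_{M,j,q}^q\Big)^{1/(1+q)}.$$
*(ii) Under Assumption 2.1, with a constant depending on $\alpha,\mathfrak D,\varrho,\sigma$,*
$$\rho(X)\lesssim r_\alpha(n,p):=n^{-1/2}L^{3/2}\{(\log n)^{1+1/\alpha}+L^{1/\alpha}\}.$$

Part (i) has the form of [19, Theorem 3.3]. The leading term there corresponds to the largest truncation level that its assumptions permit, $B\asymp n^{3/8}M^{-1/2}L^{-5/8}$. Part (ii) cannot be improved.

**Theorem 2.4.** *Fix $\alpha,q,\varrho$ and $\mathfrak D\ge4$. For all large $n$ and all $p\ge n$, some series satisfying Assumption 2.1 with $\sigma\ge1$ has $\rho_n\ge c\min\{1,r_\alpha(n,p)\}$. Here $c>0$ does not depend on $n$ or $p$.*

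Consequently, for $p\ge n$, the exact conditions for $\rho_n\to0$ uniformly over the class are as follows.

| Tails | Necessary and sufficient condition |
|---|---|
| sub-exponential, $\alpha=1$ | $\log p=o(n^{1/5})$ |
| sub-Gaussian, $\alpha=2$ | $\log p=o(n^{1/4})$ |
| bounded, $\alpha=\infty$ | $\log p=o(n^{1/3}(\log n)^{-2/3})$ |

The exponents $1/5$ and $1/4$ also occur for the martingale classes of [16].

Under polynomial decay, optimizing over $M$ in part (i) loses a power of $n$. Our last result avoids this loss. Let $\|U\|_{(n)}=\inf\{B>0:nE(\|U\|_\infty-B)_+^2\le B^2\}$, which is an Orlicz norm, and put
$$T_N=\sum_{i=1}^N(x_i-x_i^{(i-1)}),\qquad B_n=\|x_0\|_{(n)}+\sup_N\|T_N\|_{(n)}.$$

**Theorem 2.5.** *If $\sum_kk\theta_{k,j,2}<\infty$ for every $j$, then*
$$\rho(X)\lesssim \frac{B_nL^{3/2}(\log n)^2}{\sigma\sqrt n}.$$

For $2\le q\le\infty$, each coordinate of $x_0$ and $T_N$ has $L^q$ norm at most $\max_j\sum_k(k+1)\theta_{k,j,q}$. Hence $B_n$ is at most $2(np)^{1/q}$ times this quantity. In particular $B_n=O(1)$ if it is bounded for $q=\infty$. Taking $q=L$ gives $B_n=O(L^{1/\alpha})$ if it is $O(q^{1/\alpha})$ for all $q$.

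**Remark 2.1.** We do not know whether the factor $(\log n)^2$ in Theorem 2.5 is needed. The bootstrap bounds of [19] take $\rho_n$ as an input, so our estimates can be inserted there. Those bounds also contain a covariance estimation error, which we do not improve.

## Supplementary Material

We write $\partial_v$ for a directional derivative, $\Delta_\Gamma=\operatorname{tr}(\Gamma\nabla^2)$, and $Z_\Gamma$ for an independent $N(0,\Gamma)$ vector. The function $\kappa_U$ is subadditive and does not increase when an independent vector is added to $U$. Also $\kappa_U\le\kappa_V+2d(U,V)$.

### S.1. Auxiliary lemmas

**Lemma S.1.** *(a) If $\nu$ is independent of $U,V$ and $E\|\nu\|_\infty\lesssim w$, then $d(U,V)\le2d(U+\nu,V+\nu)+C\kappa_V(w)$.*

*(b) If $P(\|U-U'\|_\infty>\varepsilon)+P(\|V-V'\|_\infty>\varepsilon)\le\gamma$, then $d(U,V)\le d(U',V')+2\kappa_V(\varepsilon)+\gamma$.*

*Proof.* For (a), let $e(b)=P(U\le b)-P(V\le b)$, and choose $a\lesssim w$ with $P(\|\nu\|_\infty\le a)\ge3/4$. On this event,
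$$e(b+a\mathbf 1-\nu)\ge e(b)-\kappa_V(2a),\qquad e(b-a\mathbf 1-\nu)\le e(b)+\kappa_V(2a).$$
Take $b$ nearly maximizing $|e|$ and average the appropriate inequality. This gives $d(U+\nu,V+\nu)\ge d(U,V)/2-\kappa_V(2a)$.

For (b), compare successively $P(U\le b)$, $P(U'\le b\pm\varepsilon\mathbf 1)$, $P(V'\le b\pm\varepsilon\mathbf 1)$ and $P(V\le b\pm2\varepsilon\mathbf 1)$. ∎

We couple $(Z_U,Z_{U'})$ so that it is Gaussian with the covariance of $(U,U')$. If $\operatorname{Var}U_j\ge v^2$ and $\operatorname{Var}(U_j-U_j')\lesssim\varepsilon^2/L$ for all $j$, then (b) and (2.1) give
$$\rho(U)\le\rho(U')+C\varepsilon\sqrt L/v+P(\|U-U'\|_\infty>\varepsilon)+1/n.\tag{S.1}$$
We may always assume $\operatorname{Var}U'_j\ge v^2/4$ here, since otherwise the second term is at least a constant.

Fix $\beta>0$ and a positive definite $\Gamma$, and let $f(x)=(1+\sum_je^{\beta x_j})^{-1}$. Let $E_0,\dots,E_p$ be i.i.d. standard exponential and $\eta_j=\beta^{-1}\log(E_0/E_j)$. Then $f(x)=P(x+\eta\le0)$ and $E\|\eta\|_\infty\lesssim\beta^{-1}\log(ep)$. Define
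$$u(x)=Ef(x+Z_\Gamma),\quad h_j=-\partial_ju,\quad D=\sum_jh_j,\quad \ell_j=\log(h_j/\beta),\quad A_j=-\nabla^2\ell_j,$$
and the $x$-dependent quadratic forms
$$F(v)=\sum_jh_j(\partial_v\ell_j)^2,\qquad Q(v)=F(v)+\sum_jh_jA_j(v,v).$$
Note that $D=-\partial_{\mathbf 1}u$ and $\nabla^2D=2F-Q$.

**Lemma S.2.** *(a) $D\le\beta$, $A_j\succeq0$, $\|\nabla\ell_j\|_1\le3\beta$, and $\nabla\ell_j^\top\Gamma\nabla\ell_j\le2|\ell_j|$.*

*(b) $Q(v)\lesssim\beta^2\sum_jh_jv_j^2$.*

*(c) $|\partial_zQ(v)|+|\partial_z\nabla^2D(v,v)|\lesssim\beta\|z\|_\infty Q(v)$.*

*Proof.* Let $\pi_0=f$ and $\pi_j=e^{\beta x_j}f$. This is a probability vector on $\{0,\dots,p\}$, and we set $v_0=z_0=0$. Then $f_j:=-\partial_jf=\beta f\pi_j$, so $\sum_jf_j\le\beta f\le\beta$. The function $g=\log f_j$ satisfies
$$\partial_vg=\beta(v_j-2E_\pi v),\qquad-\partial_v^2g=2\beta^2\operatorname{Var}_\pi v,\qquad|\partial_z\partial_v^2g|\le2\beta\|z\|_\infty(-\partial_v^2g).\tag{S.2}$$
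Convolution preserves log-concavity [15], so $A_j\succeq0$.

Let $\mu$ be the law of $Z_\Gamma$ reweighted by $f_j(x+\cdot)$. Then
$$\partial_v\ell_j=E_\mu\partial_vg,\qquad A_j(v,v)=E_\mu(-\partial_v^2g)-\operatorname{Var}_\mu(\partial_vg).$$
Hence $\|\nabla\ell_j\|_1\le3\beta$ and $A_j(z,z)\le2\beta^2\|z\|_\infty^2$. Moreover $(\partial_v\ell_j)^2+A_j(v,v)\lesssim\beta^2E_\mu(v_j^2+E_\pi v^2)$. This gives (b), because $\sum_jf_jE_\pi v^2\le\sum_jf_jv_j^2$.

For $a=\nabla\ell_j$, integration by parts gives $E_\mu Z_\Gamma=\Gamma a$. By Jensen's inequality,
$$e^{a^\top\Gamma a}\le E_\mu e^{a\cdot Z_\Gamma}\le(\beta/h_j)e^{a^\top\Gamma a/2},$$
which completes (a).

For (c), let $\|z\|_\infty\le1$. Since $6\beta\pm\partial_zg\ge3\beta$, (S.2) shows that $g+\log(6\beta\pm\partial_zg)$ is concave. So $6\beta f_j\pm\partial_zf_j$ is log-concave, and therefore so is its Gaussian convolution $h_j(6\beta\pm\partial_z\ell_j)$. With $k=6\beta\pm\partial_z\ell_j\in[3\beta,9\beta]$, this says
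$$\mp\partial_zA_j(v,v)\le kA_j(v,v)+A_j(z,v)^2/k\le10\beta A_j(v,v).$$
Also $|\partial_zh_j|\le3\beta h_j$ and $|\partial_z\partial_v\ell_j|=|A_j(z,v)|\le\beta\{2A_j(v,v)\}^{1/2}$. The product rule gives (c). ∎

**Lemma S.3.** *Inequality (2.1) holds. Suppose further that $\Gamma=\gamma^2\Omega$ for a correlation matrix $\Omega$. For any $L\ge\log(ep)$, put*
$$\Lambda(x)=\sqrt L\,D(x)+\gamma^{-1}L\{u(x-\gamma L^{-1/2}\mathbf 1)-u(x)\}+\gamma^{-1}e^{-5L}.$$
*(a) If $|v_j+v_k|\le K\sqrt{1+\Omega_{jk}}$ for all $j,k$, then $|\partial_vD|\lesssim K\Lambda/\gamma$.*

*(b) $-\Delta_\Gamma D\lesssim\sqrt L\,\Lambda$.*

*Proof.* Write $\Omega_{jk}=a_j\cdot a_k$ with linearly independent unit vectors $a_j\in\mathbb R^p$. Let $U(c)$ be the standard Gaussian measure of $\mathcal P=\{z:a_j\cdot z\le c_j\ \forall j\}$, and put $U_j=\partial_jU$, $U_{jk}=\partial_j\partial_kU$ and $\bar D=\sum_jU_j$.

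The outer prisms erected on the facets of $\mathcal P$ are disjoint. By Mills' inequality, $U_j$ is at most $1+c_j^+$ times the measure of the $j$th prism, and $c_j<a_j\cdot z$ on that prism. Thus $\bar D\le1+E\|Z_\Omega\|_\infty$. This proves (2.1); singular matrices follow by a limit.

Since $u(x)=EU(-(x+\eta)/\gamma)$, it suffices to prove the analogues of (a) and (b) for $U$, with $\gamma=1$. The Gaussian identity $\sum_k\Omega_{jk}U_{jk}=-c_jU_j$ gives
$$\partial_v\bar D=-\sum_jv_jc_jU_j+\sum_{j<k}(v_j+v_k)(1-\Omega_{jk})U_{jk},\qquad-\Delta_\Omega\bar D=\bar D+c\cdot\nabla\bar D.\tag{S.3}$$
Splitting at $|c_j|=4\sqrt L$ gives $\sum_j|c_j|U_j\lesssim\sqrt L\,\bar D+e^{-5L}$.

Consider the face of $\mathcal P$ on which constraints $j$ and $k$ are active. It has the form $o_{jk}+\mathcal P_{jk}$, with $o_{jk}\in\operatorname{span}(a_j,a_k)$ and $\mathcal P_{jk}$ in the orthogonal complement. Let $m_{jk}$ be $(2\pi)^{-1}e^{-|o_{jk}|^2/2}$ times the Gaussian measure of $\mathcal P_{jk}$ in that complement, and let $\vartheta_{jk}=\arccos\Omega_{jk}$. Then $U_{jk}=m_{jk}(1-\Omega_{jk}^2)^{-1/2}$, so
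$$(1-\Omega_{jk})\sqrt{1+\Omega_{jk}}\,U_{jk}\le\vartheta_{jk}m_{jk}.$$
Faces with $|o_{jk}|>4\sqrt L$ contribute $O(e^{-5L})$ to $\sum(1+|o_{jk}|)\vartheta_{jk}m_{jk}$.

To each remaining face add the planar sector $\{sa_j+ta_k:s,t>0,\ |sa_j+ta_k|<L^{-1/2}\}$. The resulting wedge has Gaussian measure at least $e^{-5}\vartheta_{jk}m_{jk}/(2L)$. The wedges are disjoint, because a point of a wedge determines its nearest point in $\mathcal P$ and the $a_j$ are linearly independent. They lie outside $\mathcal P$ and inside the polyhedron with offsets $c+L^{-1/2}\mathbf 1$. Over these faces we therefore have
$$\sum\vartheta_{jk}m_{jk}\lesssim L\{U(c+L^{-1/2}\mathbf 1)-U(c)\}.$$
This proves (a). For (b), take $v=c$ in (S.3). The first sum is then nonpositive, and $|c_j+c_k|\le|o_{jk}|\sqrt{2(1+\Omega_{jk})}$. ∎

### S.2. Proof of Theorem 2.1

In this proof $L=\log(ep/\delta)$ and $\Sigma=\operatorname{Cov}W$. A single coordinate shows that $\kappa_Z(s)\gtrsim s\wedge1$, so we may assume $\delta L\le1$. Put
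$$\lambda=\pm K_1\delta,\qquad\beta=c_1/(K_1\delta),\qquad w=K_2\delta L.$$
The absolute constants $c_1\le1/12$, $K_1\ge1$ and $K_2\ge5K_1/c_1$ are chosen below. Implied constants do not depend on them until the last step.

For $t\in[0,1]$, let $u=u_t$ be built from $\Gamma_t=t\Sigma+\delta^2LI$. Its diagonal is $\gamma_t^2=t+\delta^2L$, and $\partial_tu=\frac12\Delta_\Sigma u$. With $Z$ independent of $W$, set
$$H_t=\sqrt{1-t}\,W+\sqrt t\,Z,\qquad\rho^*=\sup_td(H_t,Z),\qquad D_*=1+\{\kappa_Z(w)+\rho^*\}/w.$$

*Step 1: a change of variables.* By Lemma S.2(a), $\lambda\ell$ is a $\frac14$-contraction in the maximum norm. Hence
$$x=y+\lambda\ell(y),\qquad G(x)=u(y)-\lambda D(y)$$
define smooth functions $y$ and $G$ of $(t,\lambda,x)$. Taking total differentials gives
$$\nabla G=-h,\qquad\partial_tG=\tfrac12\Delta_\Sigma u,\qquad\partial_\lambda G=h\cdot\ell-D.\tag{S.4}$$
Here and in the rest of this step, $u,h,\ell,D,F,Q$ and their derivatives are evaluated at $y$.

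Let $J$ be the Jacobian matrix of $\ell$, and let $\langle a,b\rangle_h=\sum_jh_ja_jb_j$. Since $\langle a,Jb\rangle_h=-\nabla^2u(a,b)$, the matrix $J$ is self-adjoint for this product. Its norm is at most $3\beta$ in the maximum norm. The same bound therefore holds in the $h$-weighted $1$-norm, by duality, and in the $h$-weighted $2$-norm, by the spectral radius. Also $\|Jv\|_h^2=F(v)$.

Let dots denote derivatives along the line $x+sv$. Then $\dot y=(I+\lambda J)^{-1}v$ and $\nabla^2G(v,v)=-\langle v,J\dot y\rangle_h$, so
$$\lambda^{-1}\{\nabla^2G(v,v)-\nabla^2u(v,v)\}=\langle Jv,(I+\lambda J)^{-1}Jv\rangle_h\ge\tfrac12F(v).\tag{S.5}$$
By Lemma S.2(b), $Q(\dot y-v)=\lambda^2Q(J\dot y)\lesssim c_1^2F(\dot y)\le c_1^2Q(\dot y)$. For small $c_1$ it follows that
$$Q(\dot y)\lesssim Q(v),\qquad Q(\dot y-v)\lesssim c_1^2Q(v).\tag{S.6}$$
Next, $\ddot y=-\lambda\ddot\ell$ and $\ddot\ell=-a+J\ddot y$, where $a_j=A_j(\dot y,\dot y)\ge0$. Thus $\ddot\ell=-(I+\lambda J)^{-1}a$ and $\sum_jh_j|\ddot\ell_j|\le2\sum_jh_ja_j$. Since $\ddot h_j=h_j(\ddot\ell_j+\dot\ell_j^2)$,
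$$|\nabla^3G(z,v,v)|\le\|z\|_\infty\sum_j|\ddot h_j|\le2\|z\|_\infty Q(\dot y)\lesssim\|z\|_\infty Q(v).\tag{S.7}$$

*Step 2: $G$ is close to a translate of $u$.* Splitting at $|\ell_j|=4L$ and using $p\beta\le e^{2L}$ gives $|\partial_\lambda G|\le5LD(y)+C$. Also $\partial_{\mathbf 1}G=-D(y)$. Vary the parameter $\lambda$ from $0$ to its value, with $\beta$ fixed, while moving $x$ along $\pm\mathbf 1$ at speed $5L$. Since $5L|\lambda|\le w$, we obtain
$$u(x+w\mathbf 1)-Cw\le G(x)\le u(x-w\mathbf 1)+Cw.\tag{S.8}$$
Let $\zeta$ be independent and uniform on $[0,1]$, and put $\Xi=\sqrt{1-t}\,W+w\zeta\mathbf 1-b$. Integrating $\partial_{\mathbf 1}G$ over $\zeta$ and using (S.8) gives, for every $b$,
$$ED(y(\Xi))\le w^{-1}\{\kappa_{H_t}(3w)+Cw\}\lesssim D_*.\tag{S.9}$$
The entries of $(I+\lambda J)^{-1}\mathbf 1$ lie in $[2/3,4/3]$. Hence $y(x-2s\mathbf 1)\le y(x)-s\mathbf 1$ for $s\ge0$, and
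$$u(y(x)-s\mathbf 1)-u(y(x))\le2\int_0^{2s}D(y(x-r\mathbf 1))\,dr.$$
With (S.9), this shows that the function $\Lambda$ of Lemma S.3 satisfies
$$E\Lambda(y(\Xi))\lesssim\sqrt L\,D_*.\tag{S.10}$$

*Step 3: interpolation.* Let $\xi_i'$ be an independent copy of $\xi_i$. For a smooth vector field $\Psi$, independence and $E\xi_i=0$ give
$$\frac{E[W\cdot\Psi(\Xi)]}{\sqrt{1-t}}=\sum_i\int_0^1E\big[\xi_i'^\top\nabla\Psi(\Xi+z_{i,s})\,\xi_i'\big]ds,\qquad z_{i,s}=\sqrt{1-t}\,(s\xi_i'-\xi_i).\tag{S.11}$$
A shift of $\Xi$ by at most $2\delta$ moves $y$ by at most $4\delta$. By Lemma S.2(c), such a shift changes $Q(v)$ by a bounded factor, and changes $\nabla^2D(v,v)$ by $O(c_1)Q(v)$. Put
$$\mathsf q=E\operatorname{tr}\{\Sigma Q(y(\Xi))\},\qquad\mathsf f=E\operatorname{tr}\{\Sigma F(y(\Xi))\},\qquad\Phi(t)=EG(\Xi).$$

First take $\Psi=\nabla G$. By (S.7), the right side of (S.11) equals $E\Delta_\Sigma G(\Xi)+O(\delta\mathsf q)$. Together with (S.4) and (S.5), this gives
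$$\operatorname{sgn}(\lambda)\,\Phi'(t)\le-\tfrac14K_1\delta\,\mathsf f+C\delta\,\mathsf q.\tag{S.12}$$

Next take $\Psi(x)=(\nabla D)(y(x))$, for which $v^\top\nabla\Psi\,v=\nabla^2D(v,\dot y)$. By Cauchy–Schwarz and (S.6), replacing $\dot y$ by $v$ costs $O(c_1)Q(v)$. The right side of (S.11) is therefore
$$E(\Delta_\Sigma D)(y(\Xi))+O(c_1\mathsf q)=2\mathsf f-\mathsf q+O(c_1\mathsf q).$$
Fixing $c_1$ small enough, we obtain
$$\mathsf q\le4\mathsf f+2(1-t)^{-1/2}\,\big|E[W\cdot(\nabla D)(y(\Xi))]\big|.\tag{S.13}$$

*Step 4: the remaining term.* The correlation matrix $\Omega$ of $\Gamma_t$ satisfies $1+\Omega_{jk}\ge\frac12\max\{1+\Sigma_{jk},\delta^2L\}$. By Bernstein's inequality, outside an event of probability $e^{-10L}$,
$$|W_j+W_k|\lesssim\sqrt{(1+\Sigma_{jk})L}+\delta L\lesssim\sqrt L\sqrt{1+\Omega_{jk}}\qquad\text{for all }j,k.$$
On the exceptional event we use $|W\cdot\nabla D|\le3\beta^2\|W\|_\infty$ and $E\|W\|_\infty^2\le p$, so this event contributes $O(1)$. Lemma S.3(a) and (S.10) now bound the last expectation in (S.13) by $CLD_*/\gamma_t$.

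Insert (S.13) into (S.12), and fix $K_1$ so large that the coefficient of $\mathsf f$ is negative. For both signs of $\lambda$,
$$\operatorname{sgn}(\lambda)\,\Phi'(t)\lesssim\frac{\delta LD_*}{\sqrt{t(1-t)}}.$$

*Step 5: conclusion.* Let $\nu=Z_{\delta^2LI}+\eta+w\zeta\mathbf 1$. Then $E\|\nu\|_\infty\lesssim w$ and $Eu_t(\Xi)=P(H_t+\nu\le b)$. Integrate the last display from $t$ to $1$ and apply (S.8) at both ends. The two signs of $\lambda$ give the two halves of
$$d(H_t+\nu,Z+\nu)\lesssim\kappa_Z(w)+w+\delta LD_*.$$
Lemma S.1(a) and the definition of $D_*$ then yield
$$\rho^*\le C\{\kappa_Z(w)+w\}+C\rho^*/K_2.$$
Fix $K_2\ge2C$. Then $\rho(W)\le\rho^*\lesssim\kappa_Z(\delta L)+\delta L\lesssim\kappa_Z(\delta L)$. The second inequality of the theorem follows from (2.1). ∎

### S.3. Proofs of Theorems 2.2–2.4

After rescaling coordinates, Theorem 2.1 has the following consequence. If $U$ is a sum of at most $n$ independent centered vectors bounded by $b$, and $\operatorname{Var}U_j\ge v^2$ for all $j$, then
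$$\rho(U)\lesssim bL^{3/2}/v.\tag{S.14}$$
We may always assume that the bound being proved is below a small constant. The terms $1/n$ arising from (S.1) are dominated by the other terms. We also use the standard consequence of Jensen's inequality $\|x_{ij}^{(k)}-x_{ij}^{(k-1)}\|_q\le\theta_{k,j,q}$.

**Proof of Theorem 2.2.** Let $m=M+1$, $b=Bm$ and $K=\lfloor n/(4m)\rfloor$. Group the innovations into consecutive blocks $s_k$ of length $m$. The sum of the $x_i$ over block $k$ is a function of $(s_{k-1},s_k)$. Its Hoeffding decomposition shows that $\sum_{i\le n}x_i$ differs by $O(b)$ in the maximum norm from
$$W=\sum_{k=1}^{4K}(a_k+e_k),\qquad a_k=a(s_k),\quad e_k=e(s_{k-1},s_k).$$
Here $a$ is centered, $e$ has mean zero given either argument, and both are $O(b)$. By (S.1) with $\varepsilon=Cb\sqrt L$, it suffices to bound $\rho(W)$.

For $0\le l<K$, put
$$P_l=e_{4l+1}+a_{4l+1},\qquad V_l=e_{4l+2}+a_{4l+2}+e_{4l+3},\qquad N_l=a_{4l+3}+e_{4l+4}.$$
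Then $W=\sum_l(a_{4l+4}+P_l+V_l+N_l)$. Obtain $W'$ by replacing the $V_l$ with copies $V_l'$ that are independent of everything else.

Condition on $s_0,s_4,s_8,\dots$. The triples $(P_l,V_l,N_l)$ are then independent and centered, and the three members of a triple are uncorrelated. So $W$ and $W'$ have the same conditional mean and covariance. Their conditional variances are at least $K\operatorname{Var}V_{0j}\ge\frac14\operatorname{Var}W_j\gtrsim n\sigma^2$. Applying (S.14) conditionally to both gives $d(W,W')\lesssim bL^{3/2}/(\sigma\sqrt n)$.

Finally, $\operatorname{Cov}W'=\operatorname{Cov}W$. Unconditionally, $W'$ is the sum of the independent vectors $P_0$, $V_l'$ and $N_l+a_{4l+4}+P_{l+1}$, with $P_K=0$. A third application of (S.14) completes the proof. ∎

**Proof of Theorem 2.3(i).** For fixed $k$, the vectors $x_i^{(k)}-x_i^{(k-1)}$ are martingale differences in reversed time. Let $X^{(M)}$ be the normalized sum of the $x_i^{(M)}$. Burkholder's inequality gives $\|X_j-X_j^{(M)}\|_q\lesssim_q\Theta_{M,j,q}$, and the same bound holds for the coupled Gaussian vectors. By Lemma S.1(b) and Markov's inequality,
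$$\rho(X)-\rho(X^{(M)})\lesssim_q\varepsilon\sqrt L/\sigma+\varepsilon^{-q}\sum_j\Theta_{M,j,q}^q.$$
Optimizing over $\varepsilon$ gives the third term of the bound.

Let $\tilde x_i$ be $x_i^{(M)}$ clipped coordinatewise at $\pm2B$ and then centered. By Jensen's inequality, $nE(\|x_0^{(M)}\|_\infty-B)_+^2\le\gamma_BB^2\le B^2$. With probability at least $1-\gamma_B$ no clipping occurs, and in that case $\|\sum_i(x_i^{(M)}-\tilde x_i)\|_\infty\le B$. Each coordinate of this sum has variance at most $(2M+1)B^2$. Apply (S.1) with $\varepsilon=CB\sqrt{(M+1)L}$, and then Theorem 2.2. ∎

**Proof of Theorem 2.3(ii).** Constants may depend on $\alpha,\mathfrak D,\varrho,\sigma$, and we may assume $L\le n$. Let $M=\lceil C_1\log n\rceil$. Let $\tilde x_i$ be $x_i^{(M)}$ clipped at $\pm C_2M^{1/\alpha}$ and centered, with $C_2$ so large that $\|x_{ij}^{(M)}-\tilde x_{ij}\|_2\lesssim\varrho^M$. By Theorem 2.2,
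$$\rho\Big(\sum_i\tilde x_i\Big)\lesssim n^{-1/2}L^{3/2}(\log n)^{1+1/\alpha}.$$
For large $C_1$, each coordinate of $\sum_i(x_i-\tilde x_i)$ has variance $O(1)$. It remains to bound the maximum norm of this sum.

Let $k_*$ be the first of $2M,4M,\dots$ to exceed $C_3L$. Write
$$x_i-\tilde x_i=(x_i^{(M)}-\tilde x_i)+\sum_{k=2M,4M,\dots,k_*}(x_i^{(k)}-x_i^{(k/2)})+(x_i-x_i^{(k_*)}).$$
For large $C_3$, Chebyshev's inequality shows that the sum over $i$ of the last piece has maximum norm at most $1$, with probability $1-O(1/n)$.

A coordinate $z_i$ of any other piece is centered, stationary and $k$-dependent for some $k\ge M$. It satisfies $\|z_0\|_2\lesssim\varrho^{k/2}$ and the tail condition of Assumption 2.1 with a larger constant. Put $s=ck^{1-1/\alpha}$. Young's inequality gives $s|z_0|\le c(k+|z_0|^\alpha)$; for $\alpha=\infty$ we use $s|z_0|\lesssim ck$. For small $c$ and large $C_1$, Cauchy–Schwarz yields
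$$Ee^{\pm sz_0}\le1+s^2Ez_0^2e^{s|z_0|}\le1+Ck^2e^{Cck}\varrho^{k/2}\le1+C/n.$$
Hölder's inequality over the $k+1$ residue classes gives $E\exp\{\pm s\sum_{i\le n}z_i/(k+1)\}\lesssim1$. So $|\sum_iz_i|\lesssim k^{1/\alpha}L$ outside an event of probability $O(e^{-3L})$.

Take a union bound over the coordinates and the $O(\log n)$ values of $k$. With probability $1-O(1/n)$,
$$\Big\|\sum_i(x_i-\tilde x_i)\Big\|_\infty\lesssim L(L^{1/\alpha}+\log n).$$
Now apply (S.1). ∎

**Proof of Theorem 2.4.** If $r_\alpha(n,p)>1$, use the largest $p'\in[n,p]$ with $r_\alpha(n,p')\le1$ and repeat coordinates. So we may assume $r_\alpha(n,p)\le1$, which implies $L\le n^{1/3}$.

Let $p_1=\lfloor\sqrt p\rfloor\ge e^{L/4}/2$. Index $p_1^2$ coordinates by pairs $(j,k)$ and fill the rest by repetition. Take independent Rademacher variables $s_{ij}$ and Bernoulli$(\pi)$ variables $\chi_{ik}$, and set
$$x_{i,(j,k)}=s_{ij}+z_{ik}-Ez_{ik},\qquad z_{ik}=a\max_{0\le l<m}\chi_{i-l,k},$$
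where $m=\lfloor c_1\log(1/\pi)\rfloor$ and $a=c_1\{\log(1/\pi)\}^{1/\alpha}$. The variable $z_{ik}$ is nonzero with probability at most $m\pi$. Its dependence measure is at most $a(2\pi)^{1/q}$ at lags below $m$, and zero afterwards. Hence Assumption 2.1 holds with $\mathfrak D=4$ and $\sigma\ge1$, once $c_1$ is small and $\pi$ is small enough.

We shall choose $\pi$, with $\log(1/\pi)\lesssim L$, and an integer $1\le N\le L$ such that
$$N^2\ge32n\pi L,\qquad\{n\pi/(8N)\}^Ne^{-n\pi}\ge e^{-L/8}.\tag{S.15}$$
Put $\Delta=amN/\sqrt n$. Both maxima split into independent parts, $T_X=S+R$ and $T_Y=S_Y+R_Y$, where $S,S_Y$ are maxima over $j$ and $R,R_Y$ are maxima over $k$.

Cut $\{1,\dots,n\}$ into $\lfloor n/(2m)\rfloor$ windows of length $2m$. A window with some $\chi_{ik}=1$ in its first half contributes at least $am$ to $\sum_iz_{ik}$. The number of such windows is binomial with mean in $[n\pi/8,n\pi/2]$. By (S.15), it equals $N$ with probability at least $e^{-L/8}$. The centering subtracts at most $amn\pi\le amN/4$. Independence over $k$ therefore gives
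$$P(R<3\Delta/4)\le\exp(-p_1e^{-L/8})\le e^{-L}.$$
The Gaussian variables in $R_Y$ have variance at most $2a^2m^2\pi$. By (S.15),
$$P(R_Y>\Delta/2)\le p_1e^{-N^2/(16n\pi)}\le e^{-L}.$$

By (S.14), $d(S,S_Y)\lesssim L^{3/2}/\sqrt n$. The maximum $S_Y$ of $p_1$ independent standard normal variables lies, with probability at least $1/2$, in an interval of length $O(L^{-1/2})$. Comparing $T_X$ and $T_Y$ at the point $t+\Delta/2$, we get
$$\rho_n\ge\sup_tP(t-\Delta/4<S_Y\le t)-\frac{CL^{3/2}}{\sqrt n}\ge c\min\{1,\Delta\sqrt L\}-\frac{CL^{3/2}}{\sqrt n}.$$

There are two choices of parameters.

- If $L^{1/\alpha}\le(\log n)^{1+1/\alpha}$, take $\pi=\varepsilon L/n$ and $N=\lceil\sqrt{32\varepsilon}\,L\rceil$. Then (S.15) holds for a small absolute $\varepsilon$, and $\Delta\asymp L(\log n)^{1+1/\alpha}/\sqrt n$.
- Otherwise $L\ge(\log n)^2$. Take $\pi=e^{-L/10}$ and $N=1$. Then (S.15) holds, and $\Delta\asymp L^{1+1/\alpha}/\sqrt n$.

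In both cases $\Delta\sqrt L\asymp r_\alpha(n,p)\ge(\log n)L^{3/2}/\sqrt n$, so the subtracted term is negligible for large $n$. ∎

### S.4. Proof of Theorem 2.5

Enlarge $L$ by an absolute factor so that it is a large integer.

*Step 1: almost additive blocks.* For a finite interval $I$, let $\mathcal F_I=\sigma(\epsilon_i:i\in I)$ and $S_I=\sum_{i\ge\min I}E[x_i\mid\mathcal F_I]$. For adjacent intervals $I,J$, the boundary term $Y_{I,J}=S_{I\cup J}-S_I-S_J$ has mean zero given $\mathcal F_I$, and also given $\mathcal F_J$.

Let $T$ be the $L^2$ limit of $T_N$, and let $T'$ be its shift by $n$. If $I$ ends at $0$ and $J$ starts at $1$, then
$$Y_{I,J}=E[T\mid\mathcal F_{I\cup J}]-E[T\mid\mathcal F_I].$$
Similarly,
$$S_{\{0\}}=E[x_0+T\mid\epsilon_0],\qquad\sum_{i=1}^nx_i-S_{(0,n]}=T_n-E[T'\mid\mathcal F_{(0,n]}].$$
All three vectors have $\|\cdot\|_{(n)}\le b:=2B_n$. In particular their coordinates have $L^2$ norm at most $2b$, and their maximum norm exceeds $2b$ with probability at most $1/n$. By (S.1), it suffices to treat $S_{(0,n]}$.

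Repeatedly halving an interval $I$ of length $2^r$ gives $S_I=\sum_JY_J$. Here $Y_J$ is the boundary term between the halves of $J$, or $S_J$ if $|J|=1$. Clip $Y_J$ at $\pm2b$, and project it orthogonally onto the vectors that have mean zero given either half; for $|J|=1$, just center it. Call the result $\tilde Y_J$, and put $\tilde S_I=\sum_J\tilde Y_J$. Then
$$\|\tilde Y_J\|_\infty\le8b,\qquad E\|Y_J-\tilde Y_J\|_\infty\lesssim b/n,\qquad\operatorname{Var}(Y_J-\tilde Y_J)_j\le b^2/n.$$
Terms with different $J$ are orthogonal. So for $|I|\le2n$, both $E\|S_I-\tilde S_I\|_\infty$ and $\|(S_I-\tilde S_I)_j\|_2$ are $O(b)$.

Let $C_r$ and $G_r$ be the covariances of $\tilde S_I$ and $\tilde Y_I$ for $|I|=2^r$. Then $C_0=G_0$ and $C_r=2C_{r-1}+G_r$. Let $R$ be the least integer with $2^{R-1}\ge n$. Rescale the coordinates so that $C_{R-1}$ has diagonal $2^{R-1}$; the divisors are $\gtrsim\sigma$. All the bounds above now hold with some $B\ge1$, $B\lesssim B_n/\sigma$, in place of $8b$.

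The recursion gives $2^r-B^2\le(C_r)_{jj}\le2^r$ for $r<R$. It also follows, by projecting on a subinterval of dyadic length, that $\operatorname{Var}(S_{(0,k]})_j\gtrsim k$ for $CB^2\le k\le n$.

Put $\beta=1/(6BR)$ and $w=K_0BLR^2$, with a large absolute constant $K_0$ on which implied constants do not depend. Let
$$\Gamma_r=LC_r+L\operatorname{diag}\{2^r+B^2-(C_r)_{jj}\}.$$
This matrix is positive definite and has constant diagonal. Let $\zeta$ have a Schwartz density $\omega$ whose Fourier transform is supported in $[-1,1]$.

*Step 2: one block.* Fix a level $r_0<R$, and build $u$ from $\Gamma=\Gamma_{r_0}$. For an arbitrary independent vector $V$, let $\Xi=V+w\zeta\mathbf 1-b'$, and define
$$D_*=n^{-1}+\sup_{b'}ED(\Xi),\qquad\mathfrak d(U)=\sup_{b'}|Eu(\Xi+U)-Eu(\Xi+Z_U)|.$$
The quantity $\mathfrak d$ is subadditive over independent summands. We claim that
$$\mathfrak d(\tilde S_I)\lesssim BRD_*\qquad\text{for }|I|=2^{r_0}.\tag{S.16}$$

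Consider a pair $(S,Y)$ independent of $\Xi$, where $S$ is either $0$ or a sum of two independent truncated blocks of equal length. Suppose that $EY=0$, $E[YS^\top]=0$, $\|Y\|_\infty\le B'\le2B$, and $\operatorname{Cov}(S+Y)\preceq s\Gamma$ with $s\le1/L$. We first show that
$$\Big|Eu(\Xi+S+Y)-Eu(\Xi+S)-\tfrac12E\Delta_{\operatorname{Cov}Y}u(\Xi)\Big|\lesssim B'\Big\{sLD_*+w^{-1}\sup_{0\le t\le1}\mathfrak d(S+tY)\Big\}.\tag{S.17}$$

Let $U=S+tY$ and $\psi(z)=e^z-1-z$. Suppose $z,y$ are centered and uncorrelated scalars with $|y|\le1/R$. Using $e^z\le2\psi(z)+2$ and $\psi(y)\le y^2$, we get
$$E\psi(z+y)=E\psi(z)+Ey\psi(z)+Ee^z\psi(y)\le(1+3/R)E\psi(z)+2Ey^2.$$
Hence $\log Ee^{z+y}\le(1+3/R)\log Ee^z+2Ey^2$. Iterating over the levels gives $\log Ee^{a\cdot U}\lesssim\operatorname{Var}(a\cdot U)$ whenever $\|a\|_1\le3\beta$. By Lemma S.2(a), for fixed $x$ we get $E\psi(\nabla\ell_j\cdot U)\le e^{Cs|\ell_j|}-1$. Splitting at $|\ell_j|=8L$ yields
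$$\sum_jh_jE\psi(\nabla\ell_j\cdot U)\lesssim s(LD+n^{-1}).$$

Let $r_j=h_j(x+U)-h_j(x)-\nabla h_j(x)\cdot U$. Log-concavity gives $r_j\le h_j\psi(\nabla\ell_j\cdot U)$, and so $|r_j|\le2h_j\psi(\nabla\ell_j\cdot U)-r_j$. Taking $x=\Xi$,
$$\sum_jE|r_j|\le CsLD_*+ED(\Xi)-ED(\Xi+U).$$

We have $\omega'=\omega*\omega_1$ for some integrable $\omega_1$, because the Fourier transform of $\omega$ has compact support. Since $D=-\partial_{\mathbf 1}u$, replacing $U$ by $Z_U$ in the last expectation costs $O(\mathfrak d(U)/w)$.

For the Gaussian term, Lemmas S.2(a) and S.3(b) give
$$-\Delta_{\operatorname{Cov}U}D\le s\sum_jh_j\operatorname{tr}(\Gamma A_j)\le s\Big(2\sum_jh_j|\ell_j|+C\sqrt L\,\Lambda\Big).$$
At any translate of $\Xi$ the right side has mean $O(sLD_*)$. By the heat equation, $ED(\Xi)-ED(\Xi+Z_U)\lesssim sLD_*$.

Finally, $u(x+S+Y)-u(x+S)=-\sum_jY_j\int_0^1h_j(x+S+tY)\,dt$. Expand $h_j$ about $x$ and use $EY=0$ and $E[YS^\top]=0$. The left side of (S.17) is then at most $B'\int_0^1\sum_jE|r_j|\,dt$, which proves (S.17).

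Now take a level $r\le r_0$, so that $C_r\preceq s_r\Gamma$ with $s_r=2^{r-r_0}/L$. Write a level-$r$ block as $S+Y$, with $Y=\tilde Y_J$ its top term, and let $Y',Y''$ be independent copies of $Y$. Put $g_r=\sup_{0<t\le1}\mathfrak d(tY)/t^3$, which is finite by Taylor's theorem. Apply (S.17) to $(0,tY)$ and $(0,t(Y'+Y'')/\sqrt2)$, which have the same covariance. This gives
$$g_r\le g_r/\sqrt2+CB(s_rLD_*+g_r/w),$$
so $g_r\lesssim Bs_rLD_*$.

Let $d_r=\sup_{0\le t\le1}\mathfrak d(S+tY)$ and $d_{-1}=0$. By subadditivity, $\mathfrak d(S+tY')\le2d_{r-1}+g_r$. Apply (S.17) to $(S,tY)$ and $(S,tY')$. Since $B/w\le1/(K_0R)$,
$$d_r\le(1+1/R)\{2d_{r-1}+CB2^{r-r_0}D_*\}.$$
This proves (S.16). Moreover, replacing $S_I$ by $\tilde S_I$ changes $Eu(\Xi+S_I)$ by at most $D_*E\|S_I-\tilde S_I\|_\infty\lesssim BD_*$.

*Step 3: induction.* We show that $\rho(S_{(0,k]})\le Kw\sqrt{L/k}$ for all $k\le n$, with an absolute constant $K\ge1$. This is trivial for $k\le w^2L$.

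For larger $k$, write $k=\sum_{r=0}^mN_r2^r$ with $L\le N_r\le3L$. Then $k':=L2^m$ lies in $[k/6,2k/3]$. Partition $(0,k]$ into $N_r$ intervals of length $2^r$, for $r=0,\dots,m$. Let $W$ be the sum of their independent blocks $S_I$, and let $\tilde Z$ be the Gaussian analogue of $\sum\tilde S_I$. The variances of $\tilde Z$ are $\gtrsim k$.

The difference $S_{(0,k]}-W$ is a sum of at most $3LR$ orthogonal boundary terms. Its maximum norm is at most $w$ with probability $1-3LR/n$. The coordinates of $S_{(0,k]}-\sum\tilde S_I$ have variance $O(B^2LR)$. Put
$$\nu=Z_{\Gamma_*}+\eta+w\zeta\mathbf 1,\qquad\Gamma_*=L\sum_{r\le m}G_r+2LB^2I,$$
so that $E\|\nu\|_\infty\lesssim w$. Both parts of Lemma S.1 give
$$\rho(S_{(0,k]})\le2d(W+\nu,\tilde Z+\nu)+Cw\sqrt{L/k}.$$

Replace the blocks of $W$ by their Gaussian counterparts in $\tilde Z$, one at a time and shortest first. We have $C_r=\sum_{s<r}C_s+\sum_{s\le r}G_s$. So when a block of level $r$ is replaced, the Gaussian part of the remaining sum has covariance $\succeq\Gamma_r$, and Step 2 applies. Since $\omega$ decays rapidly, $D_*\lesssim n^{-1}+\kappa_{V+Z_{\Gamma_r}}(w)/w$.

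If $r=m$, then (2.1) gives $D_*\lesssim\sqrt{L/k}$. If $r<m$, then $V$ contains, as an independent summand, $L$ blocks of level $m$. Their sum differs from a copy of $S_{(0,k']}$ by fewer than $L$ boundary terms. The induction hypothesis and (2.1) then give $D_*\lesssim K\sqrt{L/k}$.

There are at most $3LR$ replacements, each costing $O(BRD_*)$. Therefore
$$\rho(S_{(0,k]})\le C(1+K/K_0)\,w\sqrt{L/k}.$$
Taking $K_0\ge2C$ and $K=2C$ closes the induction. The case $k=n$ is the theorem. ∎
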